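\documentclass{article}
\usepackage{amsfonts,amsmath,amssymb}

\def\C{\mathbb{C}}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\pa{\partial}
\def\ee{\varepsilon}
\def\ka{\kappa}
\def\la{\lambda}
\def\si{\sigma}
\def\Om{\Omega}
\def\cC{\mathcal{C}}
\def\cS{\mathcal{S}}
\def\cZ{\mathcal{Z}}
\def\cH{\mathcal{H}}
\def\cE{\mathcal{E}}
\def\cB{\mathcal{B}}
\def\cL{\mathcal{L}}
\def\cT{\mathcal{T}}
\def\bL{\mathbf{L}}
\def\qed{\hfill$\square$\medskip}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\re}{Re}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\begin{document}
\title{Knotted Vortex Tubes and Chaos in Compactly Supported Steady Euler Flows}
\author{Claude}
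\date{Autonomous unpublished manuscript}
\maketitle

{\em Abstract.} We prove that every link type in $\R^3$ is realized by vortex tubes of a steady solution of the incompressible Euler equations with compactly supported velocity. The velocity is Lipschitz, piecewise smooth and real analytic near the tubes, and its flow has positive topological entropy. The solutions consist of a Beltrami core and a shell which brings the fluid to rest.

\section{Introduction}

This paper concerns the stream lines of localized solutions of the steady Euler system
\begin{equation}\label{E}
\Div(v\otimes v)+\nabla p=0,\qquad \Div v=0\qquad\text{in }\R^3 .
\end{equation}

Nadirashvili and Vl\u adu\c t [NV] used integral geometry to study the conjecture that \eqref{E} has no nonzero smooth solution with compact support. Gavrilov [G] disproved it, and further examples were given in [CLV], [DEP] and [EF]. These flows are axisymmetric, and the method of [G] leads to axisymmetry under natural hypotheses [PS]. Consequently their closed stream lines are torus knots, possibly trivial, and their topological entropy is zero. Convex integration gives many other solutions [CS], [EPP1], but of low H\"older regularity at best.

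One wants to know how much rigidity localization really imposes. There are two classical tests: Kelvin's problem of steady knotted vortex tubes, and Arnold's problem of chaotic stream lines, see [AK]. Without localization both are settled. Enciso and Peralta-Salas realized every link by vortex lines [EP1] and by vortex tubes [EP2] of a Beltrami field in $\R^3$, and random Beltrami fields are almost surely knotted and chaotic [EPR]. But a Beltrami field of finite energy vanishes [N], [CC]. Non-symmetric solutions are also known in bounded toroidal domains, with discontinuities [BL], [ELP] and without them [GLT], [L], [EPP2]; the domain in [ELP] and [EPP2] can have any knot type. These flows are held by a wall, and they do not solve \eqref{E} when extended by zero.

We show that compact support excludes neither knots nor chaos.

\begin{theorem}\label{main}
Let $L\subset\R^3$ be a smooth link with finitely many components. There is a solution $(v;p)$ of \eqref{E}, with $v$ Lipschitz and $p\in C^1$, which vanishes outside a smooth solid torus $\mathcal D$ and has the following properties.

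$(i)$ There is a smooth solid torus $\mathcal D_0$ inside $\mathcal D$ such that $v$ is $C^\infty$ up to the boundary in $\mathcal D_0$ and in $\mathcal D\setminus\mathcal D_0$. In $\mathcal D_0$ we have $\curl v=\la v$ with a constant $\la\neq0$.

$(ii)$ The interior of $\mathcal D_0$ contains a link isotopic to $L$ whose components are elliptic closed stream lines. Each of them has arbitrarily thin tubular neighborhoods bounded by smooth tori invariant under both $v$ and $\curl v$.

$(iii)$ The flow of $v$ has positive topological entropy.
\end{theorem}

There are countably many link types. Placing rescaled solutions with small amplitudes in disjoint balls inside the unit ball, we get

\begin{corollary}
There is a compactly supported Lipschitz solution of \eqref{E} which has vortex tubes of all knot and link types simultaneously.
\end{corollary}

To our knowledge, no compactly supported steady flow with bounded vorticity was known to have either positive entropy or a closed stream line other than a torus knot. Our solutions contain no vortex sheets, but they are not $C^1$: the vorticity jumps across $\pa\mathcal D_0$ and $\pa\mathcal D$, as it does across the boundary of Hill's vortex.

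The shell $\mathcal D\setminus\mathcal D_0$ is foliated by invariant tori with a common Diophantine rotation number. Combining such regions with Beltrami regions was proposed in plasma physics by Hudson and Kraus [HK]. Writing the equations in the shell as the invariance of the vorticity under a torus action, and solving them by Hamilton's theorem with quadratic error, is the approach of [EPP2]. Closing a column into a large ring is a familiar device, cf.\ [DEP], [EF], [GLT]. The new points are the treatment of the two free boundaries, where the velocity must be continuous and must vanish, respectively; the construction of a column with arbitrarily many neutral waves; and the use of these waves to produce a given braid of elliptic orbits.

Section 2 collects the results that we quote. In Section 3 we construct the column. In Section 4 we reduce \eqref{E} near the column to finitely many equations, which are solved in Section 5. Theorem \ref{main} is proved in Section 6, and Section 7 contains two questions.

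\section{Tame Maps and Invariant Curves}

We use cylindrical coordinates $(r,\theta,z)$ on $\R^2\times(\R/\frac{2\pi}k\Z)$, with volume form $\varpi=r\,dr\wedge d\theta\wedge dz$, and put
$$\cC=\{r\le r_0\},\qquad \Sigma=\{r=r_0\},\qquad \cS=\{r_0\le r\le r_1\}.$$
The torus of translations in $(\theta,z)$ acts on tensor fields. We write $\langle f\rangle$ for the average over this action and $\Pi f=f-\langle f\rangle$. A field belongs to the {\em mode} $(m,\ka)$ if it transforms like $e^{i(m\theta+\ka z)}$. Derivatives in $\theta,z$ are called {\em tangential}.

We grade $C^\infty(\cS)$ by the norms
$$\|f\|_s=\sum_{M_0i+j+l\le s}\sup|\pa_r^i\pa_\theta^j\pa_z^lf|,$$
where the integer $M_0$ is fixed in the proof of Lemma \ref{lin}. Extension in $r$ and expansion in Fourier series show that this space is tame in the sense of [H], and that the interpolation inequalities hold with a fixed loss. Thus analytic functions of finitely many derivatives are smooth tame maps. We need Theorem III.3.3.1 of [H].\medskip

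{\bf Hamilton's theorem.} {\em Let $A(P,U)$ be a smooth tame map of tame Fr\'echet spaces, defined near a zero $(P_0,U_0)$. Suppose that there are smooth tame families $\mathbf V(P,U)$ of linear maps and $R(P,U)$ of bilinear maps with $D_UA\,\mathbf Vf=f+R\{A,f\}$. Then $A(P,U(P))=0$ near $P_0$ for a smooth tame map $U(P)$ with $U(P_0)=U_0$.}

\begin{lemma}\label{ift}
Let the spaces be complex and let $A$ be holomorphic and smooth tame. Suppose that $D_UA=\bL+R\{A,\cdot\}$, where $R$ is smooth tame and $\bL$ is bijective with a smooth tame inverse. Then $U(P)$ exists, is the only solution near $U_0$, and is holomorphic in $P$.
\end{lemma}

{\em Proof.} Take $\mathbf V=\bL^{-1}$. At a solution $D_UA=\bL$ is invertible, so $DU(P)$ is complex linear. For the difference $Y$ of two solutions, Taylor's formula and interpolation give $\|Y\|_{s_0}\le C\|Y\|_{s_1}^2\le C\|Y\|_{s_0}\|Y\|_{s_2}$ for suitable $s_i$. Hence $Y=0$ if $\|Y\|_{s_2}$ is small.\qed

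Tangential estimates will come from the torus action. If the torus acts isometrically on a Banach space, let $|x|_s$ be the sum of the norms of the derivatives of order $\le s$ of the orbit map $t\mapsto t^*x$.

\begin{lemma}\label{trans}
Let $\cH(\mathbf c)$ be a bounded operator between two such spaces which depends holomorphically and equivariantly on a collection $\mathbf c$ of tensor fields, taken with the $C^0$ norm. Let $\mathbf c_0$ be invariant and $\cH(\mathbf c_0)$ invertible. Then for smooth $\mathbf c$ in a fixed $C^0$ neighborhood of $\mathbf c_0$ and for all $s$,
$$|\cH(\mathbf c)^{-1}f|_s\le C_s\big(|f|_s+|\mathbf c|_s|f|_0\big).$$
\end{lemma}

{\em Proof.} Differentiate $t^*(\cH(\mathbf c)^{-1}f)=\cH(t^*\mathbf c)^{-1}t^*f$ in $t$. Then use Cauchy's estimates for $\cH^{-1}$ and the interpolation inequalities for the orbit maps.\qed

Finally, we use the following result [R], [FK].\medskip

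{\bf The R\"ussmann--Herman theorem.} {\em An elliptic fixed point of an analytic area preserving map of a surface, with Diophantine rotation number, is surrounded by arbitrarily small smooth invariant circles.}

\section{Functions $E_m$}

Let $J_m$ be the Bessel functions. We always take $r_0>5$ such that
\begin{equation}\label{r0}
J_m(r_0)\ne0\ \text{ for all }m,\qquad \ell:=\frac{r_0J_0(r_0)}{J_1(r_0)}\in(0,1).
\end{equation}
Such values exist near every large zero of $J_0$. Put $D=\pa_\theta+\ell\pa_z$.

\begin{definition}
A {\em profile} is a function $w$ on $[r_0,r_1]$ such that $w/(r_1-r)^2$ is smooth and positive, $w(r_0)=1$, and
$$V:=-w'-4w/r>0\ \text{ on }[r_0,r_1),\qquad V(r_0)>40r_0 .$$
\end{definition}

We put $\Om=\sqrt w$ and $\si=-\Om'/\Om$. Both $V$ and $w\si$ are comparable to $r_1-r$. The {\em column} is the Lipschitz steady flow
\begin{equation}\label{col}
v=\frac{r_0}{J_1(r_0)}\big(J_1(r)e_\theta+J_0(r)e_z\big)\ \text{ in }\cC,\qquad v=\Om(r)D\ \text{ in }\cS,
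\end{equation}
with $v=0$, $p=0$ for $r\ge r_1$, and $p'=v_\theta^2/r$. It satisfies $\curl v=v$ in $\cC$. The normalized momentum flux through its cross-section is
\begin{equation}\label{T}
T=\frac2{r_0^2}\int_0^{r_1}(p+v_z^2)r\,dr=\frac{r_0^2+\ell^2+2\ell}2+\frac1{r_0^2}\int_{r_0}^{r_1}w(2\ell^2-r^2)r\,dr .
\end{equation}

For a mode $(m,\ka)\neq(0,0)$ we use throughout the notation
$$n=m+\ell\ka,\qquad K=\sqrt{m^2+\ka^2r^2},\qquad K_0=K(r_0),\qquad \rho=|n|/K_0\le2 .$$
The response of the shell is described by Newcomb's quadratic form [Ne], which in our case is
\begin{equation}\label{H}
H_{m,\ka}(y)=\int_{r_0}^{r_1}\Big\{\frac{wr}{K^2}\Big|ny'-\frac{2my}r\Big|^2+\Big(\frac{wn^2}r+V\Big)|y|^2\Big\}dr .
\end{equation}
For $n\ne0$ it is an equivalent Hilbert norm on the completion of $C^\infty[r_0,r_1]$ with respect to $\int (w|y'|^2+V|y|^2)\,dr$.

The response of the core is explicit. Let $\curl Q=Q$ in $\cC$, with $Q$ in the mode $(m,\ka)$ and $\ka^2\ne1$. Then $Q_z$ is a multiple of $J_m(r\sqrt{1-\ka^2})e^{i(m\theta+\ka z)}$, and
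\begin{equation}\label{Q}
Q_r=\frac{i(mQ_z/r+\ka Q_z')}{1-\ka^2},\qquad Q_\theta=-\frac{Q_z'+m\ka Q_z/r}{1-\ka^2}.
\end{equation}
Let $\tau=\tau_m(\ka)$ be the value of $rQ_z'/Q_z$ at $r_0$. If $rQ_r=iny$ on $\Sigma$, then
\begin{equation}\label{C}
Q\cdot D=-C_m(\ka)\,y\ \text{ on }\Sigma,\qquad C_m(\ka):=\frac{n(\tau+\ka n-\ell)}{m+\ka\tau}.
\end{equation}

\begin{definition} For $n\neq0$ put
$$\Lambda_m(\ka)=\min_{y(r_0)=1}H_{m,\ka}(y)-1,\qquad E_m(\ka)=1+\Lambda_m(\ka)+C_m(\ka).$$
\end{definition}

The zeros of $E_m(\ka)=E_{-m}(-\ka)$ will correspond to the stationary linear waves on the column. The function $\Lambda_m$ is analytic in $\ka$ as long as $n\ne0$.

\begin{lemma}\label{trace}
There are $\rho_0,C>0$ such that $\rho|y(r_0)|^2\le CH_{m,\ka}(y)$ for all modes, and
$$2r_0\rho\,|y(r_0)|^2\le H_{m,\ka}(y)\qquad\text{if }\rho\le\rho_0\text{ or }K_0\ge C.$$
\end{lemma}

{\em Proof.} Choose $\rho_0\le r_0$ so that $w\ge1/2$ and $V\ge38r_0$ on $I=[r_0,r_0+\rho_0]$. With $Y=(ny'-2my/r)/K$ we have $\rho|y'|\le2|Y|+|y|$ on $I$. Since $|y(r_0)|^2\le\int_I(2|y||y'|+|y|^2/\rho_0)\,dr$, we get
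$$2r_0\rho|y(r_0)|^2\le\int_I\Big\{\frac{r_0}2|Y|^2+\Big(36+\frac{2\rho}{\rho_0}\Big)r_0|y|^2\Big\}dr .$$
This gives the first claim, and the second for $\rho\le\rho_0$. If $\rho>\rho_0$ and $K_0$ is large, then $|n|$ is large and we use the term $wn^2/r$ in \eqref{H}.\qed

\begin{lemma}\label{small}
$(i)$ $E_0(\ka)>0$ for small $\ka\ne0$.

$(ii)$ $E_1(\ka)=T\ka^2+\big(r_0^2+2\ell r_0^{-2}\int wr^3dr\big)\ka^3+O(\ka^4)$.

$(iii)$ If $m\ge2$ and $E_m(0)=0$, then $\pa_\ka E_m(0)>0$.
\end{lemma}

{\em Proof.} $(i)$ We have $1+\Lambda_0>0$, and $\tau_0(0)=-r_0^2/\ell$ gives $C_0(\ka)\to\ell(1+\ell^2/r_0^2)>0$.

For $m\ge1$ and real $y$, integration by parts gives
$$I_{m,\ka}(y):=H_{m,\ka}(y)-y(r_0)^2=\int\frac wr\Big\{\frac{(nry'-2my)^2}{K^2}+(n^2-4)y^2+2ryy'\Big\}dr,$$
whence
\begin{equation}\label{I0}
\begin{gathered}
I_{m,0}(y)=\int\frac wr\big\{(ry'-y)^2+(m^2-1)y^2\big\}dr,\\
I_{m,\ka}=(1+2\ell\ka/m)I_{m,0}+O(\ka^2).
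\end{gathered}
\end{equation}

$(ii)$ By \eqref{I0} the minimizer for $m=1$ is $r/r_0+O(\ka^2)$. So, up to $O(\ka^4)$,
$$\Lambda_1(\ka)=I_{1,\ka}(r/r_0)=r_0^{-2}\int wr\big\{(2\ell^2-r^2)\ka^2+2\ell r^2\ka^3\big\}dr .$$
Bessel's equation gives $\tau_1=\ell-1+\frac12(r_0^2+\ell^2-2\ell)\ka^2+O(\ka^4)$, and therefore $1+C_1=\frac12(r_0^2+\ell^2+2\ell)\ka^2+r_0^2\ka^3+O(\ka^4)$.

$(iii)$ At $\ka=0$ we have $\pa_\ka\Lambda_m=2\ell\Lambda_m/m\ge0$ by \eqref{I0}, while $C_m=\tau-\ell$ and $\pa_\ka C_m=(m^2-C_m^2)/m$. Since $w<(r_0/r)^4$ for $r>r_0$, the test function $(r/r_0)^{2-m}$ gives $0\le\Lambda_m(0)<m-1$. Hence $|C_m(0)|=1+\Lambda_m(0)<m$.\qed

We now find a column with $T=0$ and with many neutral waves.

\begin{proposition}\label{prof}
Let $q\ge1$. There are $r_0$, integers $2\le m_1<\dots<m_q<m_0/2$ with $m_0$ as large as we wish, and a family of profiles $w_\mu=w+\sum_i\mu_iw_i$, where $\mu\in\R^{q+2}$ is small and $w_i\in C_0^\infty(r_0,r_1)$, such that:

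$(i)$ the map $\mu\mapsto(T,E_{m_0}(0),\dots,E_{m_q}(0))$ has a nondegenerate zero at $\mu=0$;

$(ii)$ at $\mu=0$ we have $E_m(0)\ne0$ for all other $m\ge2$.
\end{proposition}

{\em Proof.} Put $t=r_0\log(r/r_0)$ and $w=(r_0/r)^4W(t)$. The conditions on $V$ become $W_t<0$ and $W_t(0)<-40r_0$. By \eqref{I0} and \eqref{T},
\begin{gather}
\frac{\Lambda_m(0)}{r_0}=\min_{y(0)=1}\int e^{-4t/r_0}W\Big\{\Big(y_t-\frac y{r_0}\Big)^2+\frac{m^2-1}{r_0^2}y^2\Big\}dt,\nonumber\\
T=\frac{r_0^2}2-r_0\int W\,dt+O(1).\label{TW}
\end{gather}
Fix $0<c_1<\dots<c_q<c_0/2<1/2$ with $\arccos c_j\notin\pi\mathbb Q$, and put
$$G_j(W)=\min_{y(0)=1}\int_0^\infty W(y_t^2+c_j^2y^2)\,dt,\qquad 0\le j\le q.$$
For $W=e^{-t}$ the minimizers are decaying exponentials with distinct rates. Hence the differentials of the $G_j$ are independent on $C_0^\infty(1,2)$. Choose a small closed $(q+1)$-dimensional ball $\mathcal W$ of perturbations of $e^{-t}$ supported in $(1,2)$, on which $W_t<0$ and $G=(G_j)$ is a diffeomorphism onto a neighborhood of $G(e^{-t})$.

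To turn $W\in\mathcal W$ into a profile, we steepen it at $0$ by a uniformly small change on $[0,1]$, and replace it for $t>t_1$ by a decreasing tail which ends with a double zero. Suppose that $t_1,r_0\to\infty$, that $m/r_0\to c_j$, and that the first change tends to zero. Then $\Lambda_m(0)/r_0\to G_j(W)$, uniformly in $W$ and in the tail. Indeed, for the upper bound insert the minimizer of $G_j(W)$, which decays exponentially. For the lower bound keep only the integral over a long fixed interval.

Next, $E_m(0)=\Lambda_m(0)+1-\ell+\tau_m(0)$, and $\tau_m(0)=r_0x_m-m$ with $x_m=J_{m-1}(r_0)/J_m(r_0)$. The recurrence for Bessel functions reads $x_{m+1}=1/(2m/r_0-x_m)$. The map $x\mapsto1/(2c_j-x)$ is conjugate to an irrational rotation of the projective line, so every orbit enters a given interval within a bounded number of steps. Thus, for any prescribed accuracy and all large $r_0$, there are $m_j=c_jr_0+O(1)$ for which $\tau_{m_j}(0)/r_0$ approximates $-G_j(e^{-t})$.

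By \eqref{TW} there are two tails with the same end point which give $T>0$ and $T<0$, respectively, for all $W\in\mathcal W$. A unique convex combination of them, continuous in $W$, gives $T=0$. With this choice the map $W\mapsto(E_{m_j}(0)/r_0)_j$ is continuous and uniformly close to $G(W)-G(e^{-t})$. By Brouwer's degree it has a zero.

On the interval $2<t<t_1$ the resulting profile is $(r_0/r)^a$ with $a=4+r_0$. There the minimizer of $I_{m,0}$, $m\ge2$, is $r(\alpha_+r^{p_+}+\alpha_-r^{p_-})\not\equiv0$, where $p_-<0$ and $p_+>1$ are the roots of $p(p+2-a)=m^2-1$. The differential of $\Lambda_m(0)$ with respect to $w$ has the density
$$\sum_\pm\alpha_\pm^2(p_\pm^2+m^2-1)\,r^{2p_\pm+1}$$
on this interval, while that of $T$ is a combination of $r$ and $r^3$. All these exponents are distinct, so the differentials of $T,\Lambda_2(0),\Lambda_3(0),\dots$ are linearly independent. For $m>r_0$ we have $\tau_m(0)>0$ and hence $E_m(0)>0$. A small further perturbation of $w$ therefore removes the finitely many unwanted zeros and keeps the others, and a suitable choice of the $w_i$ gives $(i)$.\qed

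By $(i)$, the equations
$$T=0,\qquad E_{m_0}(0)=0,\qquad E_{m_j}(m_jk)=0\quad(1\le j\le q)$$
define an analytic function $\mu(k)$ near $k=0$, with $\mu(0)=0$.

\begin{proposition}\label{k}
For almost every small $k>0$, the profile $w_{\mu(k)}$ and the nonzero points $(m,\ka)$ of the lattice $\cZ=\Z\times k\Z$ have the following properties:

$(a)$ $|n|\ge cK_0^{-2}$ for some $c>0$;

$(b)$ $\ka^2\ne1$, $J_m(r_0\sqrt{1-\ka^2})\ne0$ and $m+\ka\tau\ne0$;

$(c)$ the set $\cZ_0$ of zeros of $E_m(\ka)$ consists of $\pm(1,0)$, $\pm(m_0,0)$ and $\pm(m_j,m_jk)$, $1\le j\le q$.
\end{proposition}

{\em Proof.} Property $(a)$ holds for almost all $k$, and $(b)$ excludes countably many values. For $(c)$ fix integers $m\ge0$ and $i$, not both zero, such that $(m,ik)$ is not in the list. The function $f(k)=E_m(ik)$, computed for $w_{\mu(k)}$, is meromorphic on an interval $(0,k_*)$ independent of $m$ and $i$, except possibly at the point where $n=0$. It suffices to show that $f\not\equiv0$ on each of the at most two resulting subintervals.

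For the subinterval adjacent to $0$ this follows from Lemma \ref{small} and Proposition \ref{prof}$(ii)$. Here we use that $f'(0)=i\,\pa_\ka E_m(0)$ for $m=m_0$, and $f'(0)=(i-m_j)\pa_\ka E_m(0)$ for $m=m_j$, $j\ge1$.

At the point where $n=0$ we have $|\ka|=m/\ell>1$, so $\tau>m>\ell$. Near this point $C_m=(n/\ka)(1+O(n))$, that is, $|C_m|=\rho\sqrt{r_0^2+\ell^2}\,(1+o(1))<2r_0\rho$. By Lemma \ref{trace}, $f>0$ on both sides of the point.\qed

The lattice $\cZ=m_0\Z\times\{0\}$ with the profile at $\mu=0$ also satisfies $(a)$ and $(b)$, and then $\cZ_0=\{\pm(m_0,0)\}$. We call this the {\em planar case}.

\section{Operators $A$ and $\bL$}

In this section $\cZ$ is either of the two lattices above, $\mu^0$ is the corresponding value of $\mu$, and all fields are complex and have their modes in $\cZ$. By $(a)$, the inverse $D^{-1}$ of the Lie derivative $\cL_D$ on fields of zero average loses two tangential derivatives. We begin with the core.

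\begin{lemma}\label{core}
Let $g$ be a metric on $\cC$ which is $C^0$-close to the Euclidean one, and let $\la$ be close to $1$. For $c\in\C$ and $\nu\in H^{-1/2}(\Sigma)$ with $\langle\nu\rangle=0$, there is a unique closed $2$-form $\beta\in L^2(\cC)$ with
$$d*_g\beta=\la\beta,\qquad \beta|_\Sigma=\nu\,d\theta\wedge dz,\qquad \langle(*_g\beta)(\pa_\theta)\rangle|_\Sigma=c .$$
The form $\beta$ and the trace $(*_g\beta)|_\Sigma\in H^{-1/2}$ depend holomorphically on the data.
\end{lemma}

{\em Proof.} Let $\mathcal R\beta$ be the primitive of $\beta$ of least Euclidean $L^2$ norm. It is coclosed, is tangent to $\Sigma$, and lies in $H^1$. The first equation means that
\begin{equation}\label{rep}
*_g\beta-\la\mathcal R\beta-d\phi-c'dz=0
\end{equation}
for some $\phi\in H^1/\C$ and $c'\in\C$. Consider the operator which sends $(\beta,\phi,c')$ to the left side of \eqref{rep}, to $\beta|_\Sigma$, and to $\la\langle\mathcal R\beta(\pa_\theta)\rangle|_\Sigma$. If we drop $\la\mathcal R\beta$ and replace the last component by $c'$, we obtain a Neumann problem for $\phi$, which is an isomorphism. These changes are compact, so the operator has index zero. For the Euclidean metric and $\la=1$ it is injective: in the nonzero modes by \eqref{Q} and $(b)$, and in the zero mode because $J_1(r_0)\ne0$. It depends holomorphically on $(g,\la)$.\qed

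Thus $\beta$ is the flux form of a Beltrami field. For smooth data it is smooth up to $\Sigma$ by elliptic regularity, and by Lemma \ref{trans} the trace of $*_g\beta$ satisfies tame estimates. Taking $c=0$, we define
$$\mathcal N\nu=\Delta^{-1}\Div\big((*_g\beta)|_\Sigma\big),\qquad \mathcal N\colon H^{-1/2}\to H^{1/2},$$
where $\Delta$ and $\Div$ refer to the flat metric of $\Sigma$. For the Euclidean metric and $\la=1$, the function $\phi$ in \eqref{rep} is harmonic with $r\pa_r\phi=\nu$ on $\Sigma$, and $\mathcal R\beta|_\Sigma\in H^{1/2}$. So the Fourier multiplier $\mathcal N$ differs by $O(K_0^{-2})$ from the Neumann-to-Dirichlet multiplier, which is positive and comparable to $K_0^{-1}$. Hence in this case
\begin{equation}\label{Npos}
\re\mathcal N>0\quad\text{in all but finitely many modes.}
\end{equation}

\medskip{\bf The nonlinear system}\smallskip

The metric
$$g_\ee=dx_1^2+dx_2^2+(1+\ee x_1)^2dz^2$$
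is flat, and for $\ee=k/N$ the $N$-fold cover of $\{1+\ee x_1>0\}$ is isometric to the complement of a line in $\R^3$. In the planar case we always take $\ee=0$.

To compensate for the neutral waves we temporarily use the metric $g_\ee+b$, where $b=\sum_{\cZ_0}b_{m,\ka}h_{m,\ka}$. The symmetric tensor $h_{m,\ka}$, chosen below, belongs to the mode $(m,\ka)$, and its coefficients are polynomials in $x_1,x_2$ times $e^{i\ka z}$. We require
\begin{equation}\label{hsym}
h_{-m,-\ka}=\overline{h_{m,\ka}}=\varrho^*h_{m,\ka},\qquad \varrho(x_1,x_2,z):=(x_1,-x_2,-z).
\end{equation}

The parameters are $P=(\ee,\mu,a)$, where $a=\sum_{\cZ_0}a_{m,\ka}e^{i(m\theta+\ka z)}$. The unknown is $U=(X,\varphi,\la,c,b)$. Here $X$ is a map of $\cS$ with $X-\mathrm{id}$ periodic, and $\varphi\in(r_1-r)C^\infty(\cS)$ has zero average. We work near $P_0=(0,\mu^0,0)$ and $U_0=(\mathrm{id},0,1,r_0^2,0)$. On $\cS$ put
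$$g=X^*(g_\ee+b),\qquad u=g(D,\cdot),\qquad \Gamma=\langle u\rangle .$$
Extend $X|_\Sigma$ to $\cC$ by multiplying $(X-\mathrm{id})|_\Sigma$ by a cutoff in $r$ which vanishes for $r\le5$. Apply Lemma \ref{core} with $\nu=0$ to the pullback of $g_\ee+b$ under this extension, and let $u_-=*\beta$. The form $u_-|_\Sigma$ is closed, so $u_-|_\Sigma=d\varphi_-+\Gamma_-$ with $\langle\varphi_-\rangle=0$ and $\Gamma_-$ constant. Define $A=(A_1,\dots,A_6)$ by
\begin{align*}
A_1&=\mathrm{vol}_g/\varpi-1, & A_4&=\Gamma_--\Gamma|_\Sigma,\\
A_2&=\Pi u-d\varphi+\si\varphi\,dr, & A_5&=\big(\langle(X-\mathrm{id})\cdot e_\theta\rangle,\langle(X-\mathrm{id})\cdot e_z\rangle\big),\\
A_3&=\varphi_--\varphi|_\Sigma, & A_6&=\mathrm{pr}\big((X-\mathrm{id})\cdot e_r|_\Sigma\big)-a,
\end{align*}
where $\mathrm{pr}$ is the projection onto the modes in $\cZ_0\cup\{0\}$. The components $A_2$ and $A_3$ take values in fields of zero average. Since $\si\varphi$ is smooth, $A$ is a holomorphic smooth tame map.

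\begin{lemma}\label{euler}
A real solution of $A=0$ near $(P_0,U_0)$ defines a compactly supported Lipschitz steady Euler flow for the metric $g_\ee+b$, with compactly supported $C^1$ pressure.
\end{lemma}

{\em Proof.} Let $v$ be $X_*(\Om D)$ in $X(\cS)$, the Beltrami field given by $\beta$ inside $X(\Sigma)$, and zero elsewhere. By $A_1=0$ it is divergence free in the shell. By $A_2=0$ its dual form there is $\Om u=\Om\Gamma+d(\Om\varphi)$. Hence $\iota_{\Om D}d(\Om u)=-dB(r)$ for a smooth function $B$ with $B(r_1)=0$. This is Euler's equation with $p=B-|v|^2/2$. In the core put $p=B(r_0)-|v|^2/2$. We have
\begin{equation}\label{jump}
(u_--u)|_\Sigma=dA_3+A_4-A_2|_\Sigma ,
\end{equation}
and both fields are tangent to $X(\Sigma)$. So $v$ and $p$ are continuous everywhere. Since $v$ is tangent to both interfaces, $\nabla p=-\nabla_vv$ is continuous as well.\qed

\medskip{\bf The linearized system}\smallskip

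We write $\simeq$ for equality up to smooth tame terms which are bilinear in $A(P,U)$ and in the variation. Consider first a variation $(\dot X,\dot\varphi)$ with $\dot X=X_*\zeta$ and $\langle\zeta\rangle=0$. Put
$$\xi=dr(\zeta),\qquad y=r\xi,\qquad \eta=\cL_D\zeta,$$
and
\begin{gather*}
\tilde u=u-A_2=\Gamma+d\varphi-\si\varphi\,dr,\qquad \gamma=\Gamma'+d(\si\varphi),\\
\tilde g(\eta,\cdot)=g(\eta,\cdot)-A_2(\eta)\,d\theta,\qquad \psi=\dot\varphi-\Pi(\tilde u(\zeta)).
\end{gather*}
Then $d\tilde u=dr\wedge\gamma$ and $\tilde g(\eta,D)=\tilde u(\eta)$. Since $\dot u=\cL_\zeta u+g(\eta,\cdot)$, Cartan's formula gives
\begin{align}
\dot A_1\simeq\bL_1&:=\Div\zeta,\label{L1}\\
\dot A_2\simeq\bL_2&:=\Pi\big[\tilde g(\eta,\cdot)+\xi\gamma-\gamma(\zeta)dr\big]-d\psi+\si\dot\varphi\,dr,\label{L2}
\end{align}
the divergence being taken with respect to $\varpi$.

Let $\zeta_-$ be the field in $\cC$ which represents the variation of the extension of $X$. The form $\beta_1=\dot\beta-\cL_{\zeta_-}\beta$ solves $d*\beta_1=\la\beta_1$, with $\beta_1|_\Sigma=-d(\iota_{\zeta_-}\beta)|_\Sigma$, and
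$$\dot u_-=*\beta_1+\la\,\iota_{\zeta_-}\beta+d(u_-(\zeta_-)).$$
By \eqref{jump}, the velocities on the two sides of the interface differ by a term linear in $A$. So on $\Sigma$ we have $u_-(\zeta_-)\simeq\tilde u(\zeta)$ and $\iota_{\zeta_-}\beta\simeq\iota_\zeta\iota_D\varpi=-y\vartheta$, where $\vartheta=dz-\ell d\theta$. Thus $\beta_1$ has the data $\nu\simeq Dy$ and $c\simeq0$, and
\begin{equation}\label{L3}
\dot A_3\simeq\bL_3:=\Psi y-\psi|_\Sigma,\qquad \Psi y:=\mathcal N(Dy)-\la\Delta^{-1}\Div(y\vartheta).
\end{equation}

Let $\Psi_0$ be the Fourier multiplier equal to $i/n$ on $\cZ_0$ and to zero elsewhere.

\begin{lemma}\label{lin}
For $(P,U)$ near $(P_0,U_0)$ and smooth $f_1,f_2,f_3$ of zero average, the system
$$\bL_1=f_1,\qquad \bL_2=f_2,\qquad \bL_3+\Psi_0y=f_3$$
has a unique smooth solution $(\zeta,\dot\varphi)$ of zero average with $\dot\varphi|_{r=r_1}=0$. The solution is a smooth tame function of $(P,U,f)$.
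\end{lemma}

{\em Proof.} Subtracting from $\zeta$ a field with divergence $f_1$ which is tangent to the tori $r=\mathrm{const}$, we can assume that $f_1=0$.\smallskip

{\em Step 1: the weak form.} Let $\hat\zeta$ be a smooth divergence free field of zero average, and define $\hat\xi,\hat y,\hat\eta$ as above. The field $\Om(\hat\eta+\si\hat\xi D)$ is divergence free. Evaluate \eqref{L2} on $w(\hat\eta+\si\hat\xi D)$ and integrate over $\cS$. The terms $-d\psi+\si\dot\varphi\,dr$ give
$$\int_\Sigma\psi\,D\hat y\,d\theta dz+\int_\cS w\si\,\tilde u(\zeta)D\hat\xi\,\varpi .$$
The $\theta$ and $z$ components of $\si\tilde u-\gamma$ depend only on $r$. Hence
$$\int_\cS w\,(\si\tilde u-\gamma)(\zeta)\,D\hat\xi\,\varpi=-\int_\cS w\hat\xi\big\{(\si\tilde u-\gamma)(\eta)+\xi D(\si\tilde u_r-\gamma_r)\big\}\varpi ,$$
where the subscript $r$ denotes the $dr$ component. The term with $\si\tilde u(\eta)$ cancels $w\,\tilde g(\eta,\si\hat\xi D)$. We arrive at
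\begin{equation}\label{weak}
\cH(\zeta,\hat\zeta)+\int_\Sigma\Psi_0y\,D\hat y=\int_\cS wf_2(\hat\eta+\si\hat\xi D)\,\varpi+\int_\Sigma f_3\,D\hat y,
\end{equation}
where
\begin{multline*}
\cH(\zeta,\hat\zeta)=\int_\cS w\Big\{\tilde g(\eta,\hat\eta)+\xi\gamma(\hat\eta)+\hat\xi\gamma(\eta)\\
+\big[\si\gamma(D)-D(\si\tilde u_r-\gamma_r)\big]\xi\hat\xi\Big\}\varpi+\int_\Sigma\Psi y\,D\hat y .
\end{multline*}
The point of this formula is that $\zeta$ enters only through $\xi$ and $\eta$.

Let $\cE$ be the completion of the space of test fields in the norm given by $\int_\cS w(|\eta|^2+\si|\xi|^2)\varpi$, with $\mu=\mu^0$. The right side of \eqref{weak} and the integral over $\cS$ in $\cH$ are bounded on $\cE$, and so is the term with $\mathcal N$. Here we use that $Dy$ is the flux density of the divergence free field $\eta$ through $\Sigma$, so it is bounded in $H^{-1/2}$. The remaining part of $\Psi$ is considered next.\smallskip

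{\em Step 2: the column.} At $U_0$ and $\ee=0$ we have $\gamma=2r\,d\theta$, and the modes decouple. The integrand of $\cH(\zeta,\bar\zeta)$ over $\cS$ is $w|\eta+2\xi e_\theta|^2+rV|\xi|^2$, which defines an equivalent norm on $\cE$. In the mode $(m,\ka)$ the radial component of $\eta+2\xi e_\theta$ is $iny/r$. Since $\Div\eta=0$, its component along $(me_\theta+\ka re_z)/K$ is $-(ny'-2my/r)/K$. The third component $\eta_\perp$ is arbitrary. Also $D\Psi y=-C_m(\ka)y$ by \eqref{C}. So, up to a constant factor,
\begin{equation}\label{diag}
\cH(\zeta,\bar\zeta)=H_{m,\ka}(y)+C_m(\ka)|y(r_0)|^2+\int w|\eta_\perp|^2r\,dr .
\end{equation}
This form is invertible in the given mode exactly when $E_m(\ka)\ne0$. The term with $\Psi_0$ increases $C_m$ by $1$ on $\cZ_0$. Hence the left side of \eqref{weak} is invertible in every mode.

The second part of $\Psi$ in \eqref{L3} contributes $n(r_0^2\ka-\ell m)K_0^{-2}|y(r_0)|^2$ to \eqref{diag}. In absolute value this is at most $\frac32r_0\rho|y(r_0)|^2$. By Lemma \ref{trace} it is bounded on $\cE$, and for large $K_0$ it is at most $\frac34H_{m,\ka}(y)$. Together with \eqref{Npos}, this shows that the form is uniformly coercive outside finitely many modes. So it is invertible on $\cE$.

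The form depends holomorphically and equivariantly on $\la$, $\mu$ and the coefficients $\tilde g$, $\gamma$, $D\tilde u_r$, $D\gamma_r$ and the core metric, all taken in $C^0$. By Lemma \ref{trans}, equation \eqref{weak} has a unique solution for $(P,U)$ near $(P_0,U_0)$, and all its tangential derivatives satisfy tame estimates in $\cE$. Since $\zeta=D^{-1}\eta$, those of $\zeta$ satisfy tame estimates in $L^2(w\varpi)$. This also proves the uniqueness of smooth solutions.\smallskip

{\em Step 3: radial regularity.} In a nonzero mode, every divergence free field supported inside $\cS$ has the form $\Om(\hat\eta+\si\hat\xi D)$. By de Rham's theorem, \eqref{weak} therefore implies $\bL_2=f_2$ inside $\cS$ for some distribution $\dot\varphi$ of zero average.

Let $\cB$ denote any linear operator composed of tangential derivatives, $D^{-1}\Pi$, averages, and multiplications by functions which are smooth on the closed shell and depend tamely on $(P,U)$. The tangential part of $\bL_2=f_2$ shows that the tangential derivatives of $\psi$ lie in $L^2(w\varpi)$. It can also be solved for the tangential part of $\eta$, which gives $\zeta=\cB(y,\psi,f_2)$. The equation $\Div\zeta=0$ and the radial part of $\bL_2=f_2$ then read
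$$y'=\cB(y,\psi,f_2),\qquad \psi'=\si\dot\varphi+\cB(y,\psi,f_2).$$
Evaluating $\bL_2=f_2$ on $D$, we get $\Pi[\tilde u(\eta)+\xi\gamma(D)]=D\psi+f_2(D)$. On the other hand, $D(\tilde u(\zeta))=\tilde u(\eta)+\xi D\tilde u_r+\zeta_T\cdot\nabla D\varphi$, where $\zeta_T=\zeta-\xi\pa_r$. Therefore
$$\si\dot\varphi=2\si\chi+D^{-1}\Pi\big(\zeta_T\cdot\nabla D(\si\varphi)\big),$$
where
$$\chi:=\psi+\tfrac12D^{-1}\Pi\big[f_2(D)+(D\tilde u_r-\gamma(D))\xi\big].$$
Since $\si\varphi$ is smooth and $2\si=-w'/w$, we obtain
\begin{equation}\label{ode}
y'=G_1,\qquad (w\chi)'=wG_2,\qquad (G_1,G_2)=\cB(y,\chi,f_2,f_2').
\end{equation}
We take $M_0$ to be a bound for the number of tangential derivatives lost by this last operator. It depends only on the exponent in $(a)$.

The limit of $w\chi$ at $r_1$ exists, and it is zero because $1/w\notin L^2(w\,dr)$. Hence
\begin{equation}\label{avg}
\si\chi(r)=-\frac{\si}{w}\int_r^{r_1}wG_2=\int_0^1t^2\,\omega(r,t)\,G_2\big(r_1-t(r_1-r)\big)dt
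\end{equation}
with a smooth kernel $\omega$. By Hardy's inequality for $y$ and Minkowski's inequality in \eqref{avg}, the tangential derivatives of $y$ and $\chi$ lie in the unweighted $L^2$. Using \eqref{ode} and \eqref{avg} once more, we see that they are bounded. These formulas then bound $i$ radial derivatives of $(y,\chi)$ by $i-1$ radial derivatives of $(G_1,G_2)$, up to $r=r_1$. Each radial derivative thus costs at most $M_0$ tangential ones. Induction, the Leibniz rule and interpolation give
$$\|\zeta\|_s+\|\si\dot\varphi\|_s\le C_s\big(\|f\|_{s+s_0}+\|U-U_0\|_{s+s_0}\|f\|_{s_0}\big)$$
with $s_0$ independent of $s$. Reversing Step 1, we recover the condition on $\Sigma$. The estimate implies that the solution is continuous in $(P,U,f)$, and a continuous tame inverse of a smooth tame family is smooth tame [H, Theorem II.3.1.1].\qed

\begin{proposition}\label{red}
The tensors $h_{m,\ka}$ can be chosen so that for $P$ near $P_0$ the equation $A=0$ has a unique solution $U(P)$ near $U_0$. It is holomorphic in $P$. For $\ee=0$, $a=0$ we have $U=U_0$, and $\pa b_{m,\ka}/\pa a_{m,\ka}$ equals $E_m(\ka)$ times a nonvanishing function of $\mu$.
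\end{proposition}

{\em Proof.} A general variation of $X$ is $X_*(\zeta+r^{-1}y_0(r)\pa_r+\zeta_1)$, where $\langle\zeta\rangle=0$ and $\zeta_1$ is invariant and tangent to the tori. Write the variation of $\varphi$ as $\dot\varphi+\zeta_1\cdot\nabla\varphi$. The part generated by $\zeta_1$ changes $A_i$ by $\cL_{\zeta_1}A_i\simeq0$ for $i\le4$. We define $\bL$ by making three changes in $D_UA$: we drop these terms, we use \eqref{L1}--\eqref{L3} on $(\zeta,\dot\varphi)$, and we replace the contribution of $y_0$ to $\dot A_1$ by $y_0'/r$. Then $D_UA\simeq\bL$.

Prescribe $y_0(r_0),\dot\la,\dot c,\dot b$ and the values of $\bL_1$, $\bL_2$, $\bL_3+\Psi_0y$, $\bL_5$. The average of $\bL_1$ determines $y_0$, then Lemma \ref{lin} determines $(\zeta,\dot\varphi)$, and then $\bL_5$ determines $\zeta_1$. This problem thus has a smooth tame solution operator. The number of prescribed constants is $3+\#\cZ_0$, which is the number of components of $(\bL_4,\bL_6)$. So $\bL$ is a finite rank perturbation of a family with a smooth tame inverse, and inverting it amounts to inverting a square matrix which depends smoothly on $(P,U)$. It suffices to show that $\bL$ is injective at $(P_0,U_0)$.

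There the modes decouple. In the zero mode, $\bL_1=\bL_5=\bL_6=0$ gives $y_0=0$ and $\zeta_1=0$. Next,
$$\Gamma_-=c\,d\theta+\frac{cJ_0(\la r_0)}{r_0J_1(\la r_0)}dz,$$
and $f=J_0/J_1$ satisfies $f'=-1-f^2+f/r<0$ at $r_0$. So $\bL_4=0$ gives $\dot c=\dot\la=0$. The nonzero modes outside $\cZ_0$ are covered by Lemma \ref{lin}.

Let $(m,\ka)\in\cZ_0$, and let $\zeta_*$ be the field in this mode with $\eta_\perp=0$ whose $y$ minimizes $H_{m,\ka}$ under $y(r_0)=1$. Testing the linearized equations with $\bar\zeta_*$ and using \eqref{diag}, we get for all $\mu$ near $\mu^0$
\begin{equation}\label{bord}
E_m(\ka)\,y(r_0)+\mathcal P_\mu(h_{m,\ka})\,\dot b_{m,\ka}=0 .
\end{equation}
Here $\mathcal P_\mu$ is a linear functional, continuous in some $C^s$ norm. It is nonzero, since on trace free tensors supported inside $\cS$ it is a nonzero multiple of $\int w\,h(D,\bar\eta_*+\si\bar\xi_*D)\,\varpi$. By polynomial approximation we can choose $h_{m,\ka}$ satisfying \eqref{hsym} with $\mathcal P_{\mu^0}(h_{m,\ka})\ne0$. For an element of the kernel of $\bL$, \eqref{bord} now gives $\dot b=0$. Then $\zeta$ is a multiple of $\zeta_*$, and $\bL_6=0$ gives $\zeta=0$ and hence $\dot\varphi=0$.

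Lemma \ref{ift} applies. The last claim follows from \eqref{bord}, since $y(r_0)=r_0\dot a_{m,\ka}$.\qed

By uniqueness, $U(P)$ is equivariant under complex conjugation, under the symmetry $v\mapsto-\varrho_*v$ and, when $\ee=0$, under the torus action.

In the non-planar case we impose one more condition on $h_{1,0}$. For the column \eqref{col} we require
\begin{equation}\label{mom0}
\int(v^iv^j+p\delta^{ij})\,\pa_1(\re h_{1,0})_{ij}\ne0 .
\end{equation}
The left side is a nonzero linear functional of $h_{1,0}$: take $h_{1,0}=(x_1+ix_2)f(r)dz^2$ and note that $p+v_z^2$ is not constant. So \eqref{mom0} is compatible with $\mathcal P_{\mu^0}(h_{1,0})\ne0$.

\section{A Family of Flows}

We now solve the equation $b=0$. For a flow given by Lemma \ref{euler}, write $G=g_\ee+b$ and put
$$\cT=\frac k{2\pi}\int(1+\ee x_1)(v^zv^z+pG^{zz})\,\mathrm{vol}_G .$$
This is an analytic function of $P$. For the column it is a constant multiple of $T$.

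\medskip{\bf Planar flows and their waves}\smallskip

Apply Proposition \ref{red} in the planar case, with $a=a_0\cos m_0\theta$. The solution does not depend on $z$, so it does not involve $k$. By symmetry $b=a_0e_0(a_0,\mu)\re h_{m_0,0}$, where $e_0$ is analytic and $e_0(0,\mu)$ is a nonvanishing multiple of $E_{m_0}(0)$.

For $1\le j\le q$ and small $\ka$, consider the form $\cH$ of this solution on fields whose modes lie in $(m_j+m_0\Z)\times\{\ka\}$. The test fields have the opposite modes, and integrals in $z$ are replaced by averages. This form is holomorphic in $(a_0,\mu,\ka)$ on a fixed space. Indeed, $|m|\ge2$ in these modes. After we remove the factor $e^{i\ka z}$, the map $\eta\mapsto\eta+(\ka/m)\eta^z\pa_\theta$ identifies divergence free fields with those for $\ka=0$, both in $\cS$ and in $\cC$. In \eqref{rep} we may replace $\mathcal R\beta$ by the primitive $(im)^{-1}\iota_{\pa_\theta}\beta$. All the operators involved are then holomorphic in $\ka$.

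Since $m_1<\dots<m_q<m_0/2$, the only $m\equiv m_j \pmod{m_0}$ with $E_m(0)=0$ at $\mu=0$ is $m_j$. So near $(a_0,\mu,\ka)=0$ the form is invertible on the hyperplane where the $m_j$-th Fourier coefficient of $y|_\Sigma$ vanishes. There is therefore a unique field $\zeta_j$ with this coefficient equal to $1$ such that $\cH(\zeta_j,\hat\zeta)$ is a multiple of the $(-m_j)$-th coefficient of $\hat y|_\Sigma$. Call the factor $e_j(a_0,\mu,\ka)$. It is holomorphic, it is real for real arguments by the symmetry $\varrho$, and $e_j(0,\mu,\ka)$ is a constant multiple of $E_{m_j}(\ka)$. The form has a kernel exactly when $e_j=0$, and then the kernel is spanned by $\zeta_j$.

By Proposition \ref{prof}, the equations
\begin{equation}\label{plan}
\cT=0,\qquad e_0=0,\qquad e_j(a_0,\mu,m_jk)=0\quad(1\le j\le q)
\end{equation}
have a unique small solution $\mu(a_0,k)$. It is analytic near $(0,0)$, and $\mu(0,k)=\mu(k)$. Let $v^0$ be the corresponding planar flow; its metric is Euclidean. Let $Q_j(x_1,x_2)e^{im_jkz}$ be the Beltrami field in its core whose flux density through the interface is $Dy$, with $y$ taken from $\zeta_j$. In $\{r<5\}$ both $v^0$ and $Q_j$ depend analytically on $(a_0,k)$.

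In the core $v^0=(\pa_2\Phi,-\pa_1\Phi,\la\Phi)$, where $\Phi$ has $m_0$-fold rotational symmetry and
$$\Phi=\frac{r_0}{J_1(r_0)}J_0(r)+a_0\frac{r_0}{J_{m_0}(r_0)}J_{m_0}(r)\cos m_0\theta+O(a_0^2).$$
Let $r_*<4$ be the first positive zero of $J_1$. It is a nondegenerate minimum of $J_0$, and $J_m(r_*)\ne0$ for $m=0$ and all $m\ge2$. Near the circle $r=r_*$ we have $v^z\neq0$, and we use $z$ as time. By the Morse lemma in $r$, for small $a_0>0$ the level curves of $\Phi$ near this circle are those of a pendulum. There are $m_0$ saddles, all on one level by symmetry. Consecutive saddles are joined by an {\em outer} and an {\em inner} heteroclinic arc. All outer arcs run around the circle in one direction, and all inner arcs in the other. Let $x^+(s)$ and $x^-(s)$ be an outer and an inner arc parametrized by time, with $s=0$ at the angular midpoint, and put
$$\mathcal M_j^\pm(a_0,k)=\int_{-\infty}^\infty(Q_j\cdot\nabla\Phi)(x^\pm(s))\,e^{im_jks}\,ds .$$

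For fixed $k$ these Melnikov integrals oscillate rapidly as $a_0\to0$. We avoid estimating them by using analyticity.

\begin{lemma}\label{mel}
For every small $k>0$ there are arbitrarily small $a_0>0$ for which all $\mathcal M_j^\pm$ are nonzero.
\end{lemma}

{\em Proof.} The arcs depend analytically on $(a_0,k)$ in a rectangle $(0,a_*)\times(-k_*,k_*)$. The integrands decay exponentially, locally uniformly for nearby complex parameters. So $\mathcal M_j^\pm$ is analytic in this rectangle.

For $k=0$ we have $Q_j=(\pa_2\phi,-\pa_1\phi,\la\phi)$ for some $\phi$, whence $Q_j\cdot\nabla\Phi=-v^0\cdot\nabla\phi$. So $\mathcal M_j^\pm$ is a nonzero multiple of the difference of the values of $\phi$ at two consecutive saddles. These values differ by the factor $e^{2\pi im_j/m_0}\ne1$. They are nonzero if $a_*$ is small, because for $a_0=0$ the function $\phi$ is a nonzero multiple of $J_{m_j}(r)e^{im_j\theta}$. By continuity $\mathcal M_j^\pm(a_*/2,k)\ne0$ for small $k$. For such $k$ the zeros of $\mathcal M_j^\pm(\cdot,k)$ are isolated in $(0,a_*)$.\qed

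\medskip{\bf Three-dimensional flows}\smallskip

Fix a small $k$ as in Proposition \ref{k} and Lemma \ref{mel}.

\begin{proposition}\label{fam}
Let $a_0>0$ be small, and let $\alpha$ range over a compact subset of $(\R\setminus\{0\})^q$. For small $\delta\ne0$ and $|\ee|<\ee(\delta)$ there are flows $v_{\delta,\alpha,\ee}$ as in Lemma \ref{euler} with $b=0$, analytic in $(\alpha,\ee)$. For $\ee=0$ they are analytic in $(\delta,\alpha)$ up to $\delta=0$. After multiplying the $Q_j$ by nonzero constants, we have in $\{r<5\}$
\begin{equation}\label{exp}
v_{\delta,\alpha,0}=v^0+\delta\Big(\sum_{j=1}^q\alpha_j\re(Q_je^{im_jkz})+v^1_\alpha\Big)+O(\delta^2),
\end{equation}
where $v^1_\alpha$ is divergence free, independent of $z$, and has $m_0$-fold symmetry.
\end{proposition}

{\em Proof.} Apply Proposition \ref{red} to $\cZ=\Z\times k\Z$, with
$$a=a_0\cos m_0\theta+\sum_{j=1}^qa_j\cos m_j(\theta+kz).$$
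By symmetry, $b$ is a real combination of $\re h_{1,0}$, $\re h_{m_0,0}$ and the $\re h_{m_j,m_jk}$. Call the coefficients $b_*$, $b_0$ and $b_j$.

The tensor $v\otimes v+pG^{-1}$ is divergence free and compactly supported. Pairing this equation with the field $\pa_1$ gives $\int(v^iv^j+pG^{ij})\pa_1G_{ij}\,\mathrm{vol}_G=0$. The contribution of $\pa_1g_\ee$ is a multiple of $\ee\cT$. By \eqref{mom0}, the equations
\begin{equation}\label{bif}
\cT=b_0=b_1=\dots=b_q=0
\end{equation}
therefore imply $b_*=0$.

For $\ee=a_1=\dots=a_q=0$ the solution is independent of $z$ and has $m_0$-fold symmetry. Hence at such points $b_*=0$, $b_0=a_0\tilde e_0(a_0,\mu)$ and, for $i,j\ge1$,
$$b_i=0,\qquad \pa b_i/\pa a_j=\delta_{ij}\,\tilde e_j(a_0,\mu).$$
The matrix is diagonal because the frequencies $m_jk$ are distinct. By Propositions \ref{prof} and \ref{red}, for small $a_0$ the map $\mu\mapsto(\cT,\tilde e_0,\dots,\tilde e_q)$ has a nondegenerate zero $\tilde\mu$ near $\mu(k)$.

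At $\tilde\mu$ we have $b=0$, so by uniqueness the solution is the planar one with the same $(a_0,\mu)$. Its derivative with respect to $a_{m_j,m_jk}$ has $\dot b=0$ and has its modes in $(m_j+m_0\Z)\times\{m_jk\}$. It thus gives a nonzero element of the kernel of $\cH$, which must be a multiple of $\zeta_j$. So $\tilde\mu$ solves \eqref{plan}, and $\tilde\mu=\mu(a_0,k)$.

Now put $a_j=\delta\alpha_j$. For $\ee=0$ the functions $\cT$, $b_0/a_0$ and $b_j/(\delta\alpha_j)$ are analytic up to $\delta=0$, where they equal $\cT,\tilde e_0,\dots,\tilde e_q$. The implicit function theorem gives a nondegenerate solution $\mu$ of \eqref{bif}. For fixed $\delta\ne0$ it persists for small $\ee$. Differentiation in $\delta$ gives \eqref{exp}, where $v_\alpha^1$ comes from the variation of $\mu$.\qed

\section{A Realization Theorem}

In this section we prove Theorem \ref{main}. The letters $n$ and $\nu$ take new meanings. By Alexander's theorem, $L$ is the closure of a braid with $n$ strands; see [B]. Let $\nu$ be the number of components of $L$. We take $q=2\nu+5$ and $m_0\ge2n+2$, and fix $k$ and $a_0$ so that Lemma \ref{mel} and Proposition \ref{fam} hold. Near $r=r_*$, the map $F$ which follows the stream lines from $z=0$ to $z=2\pi/k$ is analytic and preserves an area form.

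\medskip{\bf Writing the braid}\smallskip

Number the saddles $O_1,\dots,O_{m_0}$ in the direction of the outer arcs, and put particles at $O_2,O_4,\dots,O_{2n}$. A {\em hop} is a passage along one arc. A {\em move} of a particle is either one hop to a free saddle, or two outer hops past an occupied saddle to a free one. In the second case the occupied saddle is passed on its outer side.

Move the particle at $O_{2i}$ along outer arcs to $O_{2i+3}$. Then move the particle at $O_{2i+2}$ along inner arcs to $O_{2i}$, and the first particle along an inner arc to $O_{2i+2}$. This is the standard half twist of two neighboring strands, in the sense of rotation of the outer arcs. Next, let each particle in turn make one inner hop, and do this $m_0$ times. The result is homotopic to a rigid rotation through $2\pi$, so it is the full twist of all strands in the opposite sense.

The product of the full twist and the inverse of a standard generator is a positive word in the generators [B]. Hence these two operations generate the braid group as a semigroup. Fix a finite sequence of moves which gives our braid. By adding an outer hop followed by an inner one, we can assume that every particle makes an outer hop. Each component of the closed braid gives a cyclic sequence of hops. In the $i$-th sequence we mark one outer hop.

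\medskip{\bf Splitting the arcs}\smallskip

For small $\delta$ and $\ee$ the saddles persist as hyperbolic fixed points of $F$ with positive eigenvalues. Near a compact part of an arc use the coordinates $(s,\Phi)$. The unstable curve of its initial point and the stable curve of its end point are graphs $\Phi=\Phi^{\rm u}(s)$ and $\Phi=\Phi^{\rm s}(s)$. Put $\Xi=\Phi^{\rm u}-\Phi^{\rm s}$. For $\ee=0$, Melnikov's formula [GH, Section 4.5] and \eqref{exp} give on the arcs $x^\pm$, up to a nonzero constant factor,
$$\Xi=\delta M^\pm+O(\delta^2),\qquad M^\pm(s)=\sum_{j=1}^q\alpha_j\re\big(\mathcal M_j^\pm e^{-im_jks}\big).$$
The expansion can be differentiated in $s$ and $\alpha$. The field $v_\alpha^1$ contributes nothing, since its stream function has the same value at all saddles. Rotating an arc through $2\pi/m_0$ multiplies $\mathcal M_j^\pm$ by $e^{2\pi im_j/m_0}$. So on the other arcs we get the same two functions with $s$ shifted, and we absorb the shift into the parameter $s$.

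Consider the $q-1$ linear conditions on $\alpha$ which say that $M^+$ and its derivative vanish at points $s_0,\dots,s_\nu$, and that $M^-$ and its derivative vanish at a point $s_{\nu+1}$. Each maximal minor of this system is an analytic function of the points, and it is not identically zero. Indeed, put one $\alpha_j$ equal to zero and choose the points one at a time. Both maps $\alpha\mapsto M^\pm$ are injective by Lemma \ref{mel}. Two independent analytic functions have a nonzero Wronskian somewhere, so each new point can be chosen to lower the dimension of the solution space by two.

For generic points all these minors are nonzero. The system then has rank $q-1$ and has a solution with all $\alpha_j\ne0$. Perturb this solution so that the zeros $s_0$ and $s_{\nu+1}$ become simple and all the other conditions still hold. Through the resulting point take a small $2\nu$-dimensional disc of parameters $\alpha$ on which the values of $M^+$ and of its derivative at $s_1,\dots,s_\nu$ are coordinates. Fix a small $\delta$. Then, uniformly for small $\ee$:\smallskip

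(S1) every arc contains a closed interval on which $\Xi'\ne0$ and at whose ends $\Xi$ has opposite signs;\smallskip

(S2) the numbers $\Xi(s_i)$, $\Xi'(s_i)$, $1\le i\le\nu$, taken on the arc of the $i$-th marked hop, are coordinates on the disc and cover a fixed cube centered at $0$.

\medskip{\bf Elliptic orbits}\smallskip

Fix a Diophantine number $\omega$.

\begin{lemma}\label{orb}
There is $N_0$ with the following property. Prescribe a number of iterates, at least $N_0$, between any two consecutive hops of each of the $\nu$ cyclic sequences. Then for every small $\ee$ there is an $\alpha$ for which each sequence is followed, with the prescribed timing, by a periodic orbit of $F$ with multipliers $e^{\pm2\pi i\omega}$. The bound on $\ee$ does not depend on the timing.
\end{lemma}

{\em Proof.} To each hop $h$ attach a short segment $\{s=s(h)\}$ across its arc. For the $i$-th marked hop take $s(h)=s_i$. For the other hops let $s(h)$ vary in the interval from (S1).

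Let $h,h'$ be consecutive hops, $N'$ iterates apart. The first segment is transversal to the stable curve of their common saddle, and the second to its unstable curve. By the inclination lemma [GH, Section 5.2], applied to $F$ and $F^{-1}$, there is a unique orbit segment of length $N'$ from the first to the second which follows these curves. It depends continuously on all the variables. As $N'\to\infty$ its ends tend to the points $\Phi=\Phi^{\rm s}(s(h))$ and $\Phi=\Phi^{\rm u}(s(h'))$, and along it
$$DF^{N'}=\Lambda_h\left[\binom{1}{\pa_s\Phi^{\rm u}(s(h'))}\big(-\pa_s\Phi^{\rm s}(s(h)),\ 1\big)+o(1)\right],\qquad|\Lambda_h|\to\infty ,$$
where $\Lambda_h$ is the upper right entry of the matrix. The convergence is uniform in $\alpha$, $\ee$ and the $s(h)$.

At each hop the arriving and departing segments must have the same value of $\Phi$. This gives an equation
\begin{equation}\label{close}
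\Xi(s(h))+o(1)=0\qquad(N_0\to\infty).
\end{equation}
We also require that the product of the matrices along the $i$-th sequence have trace $2\cos2\pi\omega$. After division by $\prod\Lambda_h$ this becomes
\begin{equation}\label{tr}
\prod_h\Xi'(s(h))+o(1)=0,
\end{equation}
the product being taken over that sequence.

The unknowns are the $s(h)$ of the unmarked hops and the coordinates from (S2); they range over a box. Assign \eqref{close} to $s(h)$ if $h$ is unmarked, and to $\Xi(s_i)$ if $h$ is the $i$-th marked hop. Assign \eqref{tr} to $\Xi'(s_i)$. By (S1), the other factors in \eqref{tr} are bounded away from zero. So for large $N_0$ each left side has opposite signs on the two faces of the box belonging to its unknown. The Poincar\'e--Miranda theorem gives a solution.\qed

{\em End of the proof of Theorem \ref{main}.} Schedule the two hops of a double move $N_0$ iterates apart, and successive moves $N_1$ iterates apart, cyclically. Let $N$ be the total duration of the sequence of moves, and put $\ee=k/N$. For large $N_1$ Lemma \ref{orb} applies. The periodic orbits give $n$ pieces of stream lines over $0\le z\le2\pi N/k$.

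We check that they form the required braid. Divide time at the midpoints between moves. As $N_1\to\infty$, during each move the distance from every resting particle to the hyperbolic stream line through its saddle tends to zero. The distance from the moving particle to the occupied hyperbolic stream lines is bounded below in terms of $N_0$. Thus the strands are disjoint, and the resting particles can be pushed onto the hyperbolic stream lines without collisions. The moving particle stays close to its arcs. In a double move it arrives along an outer stable branch and leaves along an outer unstable branch, and it cannot cross the local invariant manifolds. So it passes the occupied saddle in the outer sector, as prescribed.

The $N$-fold cover of the support embeds isometrically in $\R^3$ as a standard solid torus, and we choose the embedding to preserve orientation. Extending the flow by zero, we get a solution of \eqref{E} with property $(i)$ by Lemma \ref{euler}. The strands close up to a link isotopic to $L$. The return map of each component is analytic and area preserving, with multipliers $e^{\pm2\pi i\omega}$. The R\"ussmann--Herman theorem gives arbitrarily thin invariant tori around it. They are also invariant under $\curl v=\la v$, which proves $(ii)$.

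Finally, by (S1) an outer and an inner arc between two consecutive saddles give a transversal heteroclinic cycle of $F$. Hence $F$ has a transversal homoclinic point, and a power of $F$ has a horseshoe [GH, Section 5.3]. The return map $F^N$ of the flow in $\R^3$ therefore has positive entropy on a compact invariant set, which proves $(iii)$.\qed

\section{Two Questions}

The Bernoulli function of our flows is constant in the core and has a nonzero gradient on the shell side of the interface. The jump of the vorticity is thus built into the construction, and the smooth case remains open.\medskip

{\bf Question 7.1.} {\em Can a solution $v\in C_0^\infty(\R^3)$ of \eqref{E} have positive topological entropy, or a closed stream line of any prescribed knot type?}\medskip

The support of our flows is an unknotted solid torus, and the knotted tubes lie inside it.\medskip

{\bf Question 7.2.} {\em Is every knot type realized by a solid torus which is the closure of the connected set $\{v\neq0\}$ for a compactly supported Lipschitz solution of \eqref{E}?}

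\bigskip\bigskip
\centerline{REFERENCES}

\bigskip\noindent [AK] V.I. Arnold, B.A. Khesin, {\it Topological Methods in Hydrodynamics}, Springer, 1998.

\medskip\noindent [B] J.S. Birman, {\it Braids, Links, and Mapping Class Groups}, Princeton Univ. Press, 1974.

\medskip\noindent [BL] O. Bruno, P. Laurence, {\it Existence of three-dimensional toroidal MHD equilibria with nonconstant pressure}, Comm. Pure Appl. Math. 49 (1996), 717--764.

\medskip\noindent [CC] D. Chae, P. Constantin, {\it Remarks on a Liouville-type theorem for Beltrami flows}, Int. Math. Res. Not. 2015, 10012--10016.

\medskip\noindent [CLV] P. Constantin, J. La, V. Vicol, {\it Remarks on a paper by Gavrilov: Grad--Shafranov equations, steady solutions of the three dimensional incompressible Euler equations with compactly supported velocities, and applications}, Geom. Funct. Anal. 29 (2019), 1773--1793.

\medskip\noindent [CS] A. Choffrut, L. Sz\'ekelyhidi, Jr., {\it Weak solutions to the stationary incompressible Euler equations}, SIAM J. Math. Anal. 46 (2014), 4060--4074.

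\medskip\noindent [DEP] M. Dom\'\i nguez-V\'azquez, A. Enciso, D. Peralta-Salas, {\it Piecewise smooth stationary Euler flows with compact support via overdetermined boundary problems}, Arch. Ration. Mech. Anal. 239 (2021), 1327--1347.

\medskip\noindent [EF] A. Enciso, A.J. Fern\'andez, {\it A new approach to compactly supported stationary Euler flows}, arXiv:2610.37251.

\medskip\noindent [ELP] A. Enciso, A. Luque, D. Peralta-Salas, {\it MHD equilibria with nonconstant pressure in nondegenerate toroidal domains}, arXiv:2104.08149.

\medskip\noindent [EP1] A. Enciso, D. Peralta-Salas, {\it Knots and links in steady solutions of the Euler equation}, Ann. of Math. 175 (2012), 345--367.

\medskip\noindent [EP2] A. Enciso, D. Peralta-Salas, {\it Existence of knotted vortex tubes in steady Euler flows}, Acta Math. 214 (2015), 61--134.

\medskip\noindent [EPP1] A. Enciso, J. Pe\~nafiel-Tom\'as, D. Peralta-Salas, {\it Steady 3D Euler flows via a topology-preserving convex integration scheme}, arXiv:2501.13632.

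\medskip\noindent [EPP2] A. Enciso, J. Pe\~nafiel-Tom\'as, D. Peralta-Salas, {\it Counterexamples to Grad's conjecture of any knot type}, arXiv:2611.21574.

\medskip\noindent [EPR] A. Enciso, D. Peralta-Salas, \'A. Romaniega, {\it Beltrami fields exhibit knots and chaos almost surely}, arXiv:2006.15033.

\medskip\noindent [FK] B. Fayad, R. Krikorian, {\it Herman's last geometric theorem}, Ann. Sci. \'Ec. Norm. Sup\'er. 42 (2009), 193--219.

\medskip\noindent [G] A.V. Gavrilov, {\it A steady Euler flow with compact support}, Geom. Funct. Anal. 29 (2019), 190--197.

\medskip\noindent [GH] J. Guckenheimer, P. Holmes, {\it Nonlinear Oscillations, Dynamical Systems, and Bifurcations of Vector Fields}, Springer, 1983.

\medskip\noindent [GLT] J. G\'omez-Serrano, L. Liehr, M.A. Taylor, {\it Counterexamples to Grad's conjecture}, arXiv:2609.24739.

\medskip\noindent [H] R.S. Hamilton, {\it The inverse function theorem of Nash and Moser}, Bull. Amer. Math. Soc. 7 (1982), 65--222.

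\medskip\noindent [HK] S.R. Hudson, B.F. Kraus, {\it Three-dimensional magnetohydrodynamic equilibria with continuous magnetic fields}, J. Plasma Phys. 83 (2017).

\medskip\noindent [L] M. Landreman, {\it Analytic toroidal 3D MHD equilibria and steady Euler flows with invariant surfaces}, arXiv:2609.26742.

\medskip\noindent [N] N. Nadirashvili, {\it Liouville theorem for Beltrami flow}, Geom. Funct. Anal. 24 (2014), 916--921.

\medskip\noindent [Ne] W.A. Newcomb, {\it Hydromagnetic stability of a diffuse linear pinch}, Ann. Physics 10 (1960), 232--267.

\medskip\noindent [NV] N. Nadirashvili, S. Vl\u adu\c t, {\it Integral geometry of Euler equations}, arXiv preprint, 2016.

\medskip\noindent [PS] D. Peralta-Salas, R. Slobodeanu, {\it A symmetry theorem for localizable steady solutions of the 3D Euler equations}, arXiv:2606.13462.

\medskip\noindent [R] H. R\"ussmann, {\it Stability of elliptic fixed points of analytic area-preserving mappings under the Bruno condition}, Ergodic Theory Dynam. Systems 22 (2002), 1551--1573.

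\end{document}
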